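\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algcompatible}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title{\LARGE\bf Ergodic theory, Hankel data matrices and the spectral
multiplicity of approximately transitive systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that approximate transitivity, in the sense of Connes and Woods, implies neither simple spectrum nor funny rank one. We construct a weakly mixing, probability-preserving transformation which is approximately transitive in $L^p$ for every $1\le p<2$, and whose Koopman operator has homogeneous infinite multiplicity on the functions of zero mean. By a theorem of Hawkins and Robinson, the range of $p$ cannot be enlarged to include $2$. The proof is phrased in terms of the correspondence between Hankel matrices of data and Krylov sequences of observables, which underlies the convergence theory of Dynamic Mode Decomposition. We prescribe finite data records and recover the system as their limit. In these records, every nonnegative observable is close in $L^p$ to a nonnegative combination of the columns of one Hankel matrix, while the Fourier-transformed data matrices keep nearly equal singular values. The records are built from parabolas over finite fields and a random labeling.
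\end{abstract}

\section{Introduction}

Approximate transitivity was introduced in 1985 by Connes and Woods \cite{CW} to characterize the infinite tensor products of finite type I factors (ITPFI factors) through their flow of weights. It has since been studied as a property of dynamical systems in its own right \cite{HR,DQ,GH,AL1,AL2}. We recall the definition for a single transformation, and refer to \cite{KL} for its place in spectral theory.

Consider an invertible map $T$ preserving the measure of a standard probability space $(M,\mu)$, and its Koopman operator
\begin{equation}
Uf=f\circ T,\qquad f\in L^p(M,\mu),\quad 1\le p<\infty .
\end{equation}
The system is called \emph{AT($p$)} if, for all nonnegative $f_1,\dots,f_n\in L^p$ and every $\eps>0$, there are a nonnegative $f\in L^p$ and polynomials $R_1,\dots,R_n$ with nonnegative coefficients such that
\begin{equation}\label{eq:AT}
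\|R_i(U)f-f_i\|_p<\eps,\qquad i=1,\dots,n .
\end{equation}
It is \emph{approximately transitive} (AT) if it is AT($1$). In other words, any finite list of nonnegative observables can be approximately reconstructed from the Krylov sequence $f,Uf,U^2f,\dots$ of a single one, using nonnegative weights.

A related property is \emph{simple spectrum}, which means that the functions $U^tf$, $t\in\Z$, span a dense subspace of $L^2$ for some $f$. Systems of rank one, and more generally of funny rank one \cite{Fer}, have both properties. Connes and Woods proved that AT systems are ergodic and have zero entropy, and Hawkins and Robinson \cite{HR} proved that AT($2$) implies simple spectrum. Two questions going back to this period are whether AT itself implies simple spectrum, and whether it implies funny rank one (see \cite{DQ,AL1,KL}). To our knowledge both have remained open, and no AT transformation of multiplicity greater than one was known.

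In this paper we answer both questions in the negative. We prove (Proposition \ref{prop:main}) that \emph{there is a weakly mixing transformation which is AT($p$) for all $1\le p<2$ and has homogeneous spectrum of infinite multiplicity}. Thus approximate transitivity gives no bound on the multiplicity, and the theorem of Hawkins and Robinson fails for every exponent below $2$.

Earlier work mostly gives obstructions to AT. Dooley and Quas \cite{DQ} found a combinatorial necessary condition and used it to exhibit zero-entropy systems that are not AT. El Abdalaoui and Lema\'nczyk gave spectral criteria for the failure of AT \cite{AL1}, and showed that simple spectrum does not imply AT for actions of certain abelian groups \cite{AL2}. For approximation with weights of arbitrary sign, Hu, Xu and Zhang \cite{HXZ} recently proved that positive entropy forces infinite multiplicity in $L^1$, completing a theorem of Iwanik for $p>1$ \cite{Iw}.

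Our Hankel-matrix language comes from the analysis of Dynamic Mode Decomposition by Arbabi and Mezi\'c \cite{AM}. They observed that the columns of a Hankel matrix of data sample a Krylov sequence, and that along an ergodic trajectory the Gramians and singular values of data matrices converge to those of the observables. They used this to compute the spectrum of a given system. We work in the opposite direction: we design data whose Hankel matrices have the two properties we want, and then build a system that produces these data. The limiting procedure is a form of the periodic approximation of Katok and Stepin \cite{KS}.

The design draws on three further ideas. First, a matrix that is far from low rank in $L^2$ can be close to low rank in $L^p$ for $p<2$, as happens for the Walsh system \cite{AW,Mal}. Second, approximating a prescribed table of distributions by convolutions is the problem of \emph{additive randomized encoding} in cryptography. There, a Fourier obstruction to exact encodings \cite{HIKR} is known to disappear in total variation \cite{BEGI}. That fact suggested our approach, but a finite invariant measure requires the convolutions to fill the whole group evenly, and we use a different construction. Third, our random labeling is modeled on the random codes of quantum information theory \cite{HHWY}. No result from these three sources is needed in the proofs.

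The paper is arranged as follows. Section \ref{sec:review} recalls the facts we need about multiplicity. In Section \ref{sec:models} we introduce finite models and construct their limit. Section \ref{sec:svd} relates the singular values of the data to the multiplicity of the limit. Section \ref{sec:parabola} contains the finite construction on which the result rests, and Section \ref{sec:main} iterates it to prove the main result. Some consequences are given in Section \ref{sec:applications}, and Section \ref{sec:summary} lists the questions that remain.

\section{Review of spectral multiplicity}\label{sec:review}

All function spaces are complex, finite sets carry the uniform probability measure, and $L^2_0$ denotes the functions of zero mean. We write $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm. The letter $E$ always denotes a nonzero finite-dimensional Hilbert space, and for a linear map $A$ defined on $E$ we let
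\[
s(A)=\min_{\|v\|=1}\|Av\|
\]
be its smallest singular value.

By the spectral theorem, $L^2_0(M)$ is a direct integral of Hilbert spaces $\mathcal H_\zeta$ over the unit circle, on which $U$ acts as multiplication by $\zeta$. The function $\dim\mathcal H_\zeta$ is the \emph{multiplicity function}. We say that $T$ has \emph{homogeneous spectrum of infinite multiplicity} if this function is infinite almost everywhere with respect to the maximal spectral type. In that case no finite family of Krylov sequences spans a dense subspace of $L^2$.

A finite family of observables will be described by a linear map $F:E\to L^2_0(M)$. Its \emph{spectral measure} $\Sigma$ takes values in the positive semidefinite operators on $E$, and is defined by
\begin{equation}\label{eq:Sigma}
\langle U^tFv,Fv'\rangle=\int\zeta^t\,\langle d\Sigma(\zeta)v,v'\rangle,\qquad t\in\Z .
\end{equation}
Put $\sigma=\tr\Sigma$ and $d\Sigma=W\,d\sigma$. Up to a scalar, $W(\zeta)$ is the Gramian of the components of the family in $\mathcal H_\zeta$. Hence, if $\Pi_Z$ is the spectral projection of a Borel set $Z$,
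\begin{equation}\label{eq:rank}
\rank W(\zeta)\le\dim\mathcal H_\zeta\quad\sigma\text{-a.e.},\qquad
\|\Pi_ZF\|_\HS^2=\sigma(Z).
\end{equation}

The functions $R_i(U)f$ in \eqref{eq:AT} have a matrix $W$ of rank at most one. This is the reason AT($2$) implies simple spectrum. For $p<2$, however, the error in \eqref{eq:AT} may be a spike of height $q$ on a set of measure $q^{-2}$. Such an error tends to zero in $L^p$ as $q\to\infty$, but not in $L^2$, and it can change the rank. We will produce errors of exactly this form.

\section{Ergodic theory and Hankel-matrix representation of finite models}\label{sec:models}

In this section we pass from finite data to a dynamical system. A \emph{model} is a set $X=I\times G$, where $I$ is a finite set and $G$ is a finite abelian group. The subsets $\{h\}\times G$ are its \emph{records}. The group acts on observables by
\[
\tau_gf(h,g')=f(h,g'+g),
\]
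and a \emph{positive filter} is an operator $\sum_gw_g\tau_g$ with all $w_g\ge0$. A map $\pi$ from $X$ to a finite set is \emph{balanced} if it carries the uniform measure on each record to the uniform measure. The composition operator $C_\pi f=f\circ\pi$ is then an isometry which preserves means.

The model is \emph{cyclic} if $G=\Z_N$. It then carries the map $S(h,t)=(h,t+1)$, with Koopman operator $\tau_1$. The values of an observable $f$ on a record form a periodic time series, and the array
\begin{equation}\label{eq:Hankel}
\tilde H=\big(f,\ \tau_1f,\ \dots,\ \tau_1^nf\big),
\end{equation}
with rows indexed by $X$, is a stack of Hankel matrices, one for each record. Applying a positive filter to $f$ amounts to taking a nonnegative combination of the columns of such a matrix.

Now let $X_j=I_j\times\Z_{N_j}$, $j\ge1$, be cyclic models with $|X_j|\to\infty$. Denote their maps by $S_j$ and their Koopman operators by $U_j$. Let $\pi_j:X_{j+1}\to X_j$ be balanced maps such that
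\begin{equation}\label{eq:commute}
\pi_j\circ S_{j+1}=S_j\circ\pi_j\quad\text{outside a set of measure at most }\eps_j,
\end{equation}
where
\begin{equation}\label{eq:eps}
\eps_{j+1}\le\eps_j/2,\qquad \eps_j|X_j|\le2^{-j}.
\end{equation}
Let $M$ be the set of sequences $z=(z_j)$ with $z_j=\pi_j(z_{j+1})$, and let $\mu$ be the probability measure under which each $z_j$ is uniform. This is a nonatomic standard probability space. We regard a function on $X_i$ also as a function on $X_j$, $j\ge i$, and on $M$. Such functions are dense in $L^p(M)$ for $p<\infty$.

The next proposition says that the records are pieces of trajectories of an ergodic system, and that the Gramians of the matrices \eqref{eq:Hankel} converge to those of its Krylov sequences. It resembles the ergodic sampling in \cite{AM}.

\begin{proposition}[\textbf{Convergence of cyclic models}]\label{prop:limit}
Assume \eqref{eq:commute} and \eqref{eq:eps}. There is an invertible measure-preserving map $T$ of $(M,\mu)$ with the following properties:
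\newline (a) For all $j,n\ge1$, outside a set of measure at most $2n\eps_j$ we have $(T^tz)_j=S_j^tz_j$ for all $0\le t\le n$.
\newline (b) $T$ is ergodic.
\newline (c) If $f,f'$ are functions on $X_i$ and $t\in\Z$, then $\langle U_j^tf,f'\rangle\to\langle U^tf,f'\rangle$ as $j\to\infty$.
\end{proposition}

\begin{proof}
By \eqref{eq:commute} and the Borel--Cantelli lemma, for almost every $z$ the relation $\pi_j(S_{j+1}z_{j+1})=S_jz_j$ holds for all large $j$. So there is a unique point $Tz\in M$ with $(Tz)_j=S_jz_j$ for all large $j$. For a given $j$, this equality fails on a set of measure at most $\sum_{i\ge j}\eps_i\le2\eps_j$. Since $S_jz_j$ is uniform and $j$ can be taken arbitrarily large, each $(Tz)_i$ is uniform. Thus $T$ preserves $\mu$.

If \eqref{eq:commute} holds at $x$, the same relation for the inverse maps holds at $S_{j+1}x$. The construction therefore applies to the maps $S_j^{-1}$, and it gives an inverse of $T$. Applying the one-step estimate at $z,Tz,\dots,T^{n-1}z$ proves (a).

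Let $f$ be a function on $X_i$ and let $j>i$. The average of $f$ over each record of $X_j$ is $\int f\,d\mu$, because the maps are balanced. By (a),
\[
\frac1{N_j}\sum_{t=0}^{N_j-1}f(T^tz)=\int f\,d\mu
\]
outside a set of measure $2N_j\eps_j\le2^{1-j}$. Hence the limit in Birkhoff's theorem is constant for a dense set of observables, which proves (b). Statement (c) follows from (a) for $t\ge0$, since $f$ and $f'$ are bounded, and by taking adjoints for $t<0$.
\end{proof}

\section{Singular values of the data and multiplicity of the limit}\label{sec:svd}

We next identify a quantity, computed from the data alone, which bounds the multiplicity from below. For a model $X=I\times G$ and a character $\chi$ of $G$, define
\[
P_\chi:L^2(X)\to L^2(I),\qquad
P_\chi f(h)=\frac1{|G|}\sum_{g\in G}f(h,g)\overline{\chi(g)} .
\]
Then $f=\sum_\chi P_\chi f\otimes\chi$ and $\|f\|_2^2=\sum_\chi\|P_\chi f\|_2^2$. For $G=\Z_N$ we identify the character $t\mapsto\zeta^t$ with the $N$-th root of unity $\zeta$.

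Given a linear map $F:E\to L^2(X)$, we can view $P_\chi F$ as the data matrix at frequency $\chi$. It has one row for each record and one column for each observable. Put
\begin{equation}
\Delta(F)=\Big(\sum_\chi s(P_\chi F)^2\Big)^{1/2}.
\end{equation}
Since $|s(A)-s(A')|\le\|A-A'\|_\HS$, we have
\begin{equation}\label{eq:Lip}
\Delta(F)\le s(F),\qquad |\Delta(F)-\Delta(F')|\le\|F-F'\|_\HS .
\end{equation}
For an isometry $F$, the value $\Delta(F)=1$ means that at each frequency all the singular values are equal.

\begin{proposition}[\textbf{Infinite multiplicity from singular values}]\label{prop:mult}
In the setting of Proposition \ref{prop:limit}, assume that $|I_j|\to\infty$ and that
\begin{equation}\label{eq:keep}
\Delta(C_{\pi_j}F)\ge\Delta(F)-\eps_j
\end{equation}
for every $j$ and every isometry $F:E\to L^2_0(X_j)$. Then $T$ has homogeneous spectrum of infinite multiplicity.
\end{proposition}

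\begin{proof}
Fix $m\ge1$, let $Z=\{\zeta:\dim\mathcal H_\zeta\le m\}$, and take $i$ with $|I_i|\ge m+2$. Let $E$ be an eigenspace of $U_i$ in $L^2_0(X_i)$. Its dimension $n$ is $|I_i|$ or $|I_i|-1$, so $n>m$. Denote by $F_j$, $j\ge i$, and by $F$ the inclusions of $E$ in $L^2_0(X_j)$ and in $L^2_0(M)$. Only one frequency occurs in $F_i$, so $\Delta(F_i)=1$. By \eqref{eq:keep} and \eqref{eq:eps},
\[
\Delta(F_j)^2\ge(1-2\eps_i)^2\ge1-4\eps_i\qquad\text{for all }j\ge i .
\]

The spectral measure of $F_j$ with respect to $U_j$ is
\[
\Sigma_j=\sum_{\zeta^{N_j}=1}(P_\zeta F_j)^*(P_\zeta F_j)\,\delta_\zeta .
\]
By Proposition \ref{prop:limit}(c) and \eqref{eq:Sigma}, the measures $\Sigma_j$ converge weakly to the spectral measure $W\,d\sigma$ of $F$. Let $v(\zeta)$ be a field of unit vectors in $E$ which is constant on each of finitely many arcs, whose endpoints are not atoms of $\sigma$. Then
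\[
1-4\eps_i\le\Delta(F_j)^2\le\int\langle d\Sigma_j\,v,v\rangle\ \longrightarrow\ \int\langle Wv,v\rangle\,d\sigma .
\]
Every measurable field of unit vectors is a limit in $\sigma$-measure of such fields, and $\tr W=1$. Choosing a field of eigenvectors for the least eigenvalue of $W$, we obtain
\[
\int\lambda_{\min}(W)\,d\sigma\ge1-4\eps_i .
\]

By \eqref{eq:rank}, $\lambda_{\min}(W)=0$ almost everywhere on $Z$. Elsewhere $n\lambda_{\min}(W)\le\tr W=1$. The total mass of $\sigma$ is $n$, so
\[
\|\Pi_ZF\|_\HS^2=\sigma(Z)\le\int\big(1-n\lambda_{\min}(W)\big)\,d\sigma\le4n\eps_i .
\]
Summing over the eigenspaces of $U_i$ shows that the restriction of $\Pi_Z$ to $L^2_0(X_i)$ has squared norm at most $4|X_i|\eps_i\le2^{2-i}$. These spaces increase with $i$ and their union is dense in $L^2_0(M)$. Hence $\Pi_Z=0$, for every $m$.
\end{proof}

\section{Nonnegative reconstruction of data with full rank}\label{sec:parabola}

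We now construct data which satisfy the requirements of \eqref{eq:AT} and \eqref{eq:keep} at the same time. Call a map $D$ from a model $Y$ to a finite set \emph{$(p,\eps)$-reconstructible} if there is one function $b\ge0$ on $Y$ and, for each value $x$, a positive filter $R_x$ such that
\[
\|R_xb-\one_{\{D=x\}}\|_p<\eps .
\]
We first give a reconstructible map for which a fixed share of the spectrum has rank greater than one. We then amplify this share.

\subsection{A model built from parabolas}

Let $\F$ be the field with $q$ elements, where $q\ge9$ is a power of $3$. Let $\Tr:\F\to\Z_3$ be the trace and put $\psi(a)=e^{2\pi\mathrm i\Tr(a)/3}$. For $x\in\F^3$ let $Q(x)=x_1^2+x_2^2+x_3^2$. Consider the model
\[
Y_q=\{1,2,3\}\times(\F^3\times\F),
\]
whose points we write as $(h,x,y)$. Define $\lambda=\lambda(h,x,y)\in\F^3$ by $\lambda_i=x_i$ for $i\ne h$, and
\begin{equation}
\lambda_h=\begin{cases}
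x_h+\dfrac{y-Q(x)}{2x_h},&x_h\ne0,\\[2mm]
y,&x_h=0 .
\end{cases}
\end{equation}
The \emph{label} of the point is
\[
\Lambda(h,x,y)=(\Tr\lambda_1,\Tr\lambda_2,\Tr\lambda_3)\in\Omega:=\Z_3^3 .
\]
For a character $\chi$ of $\F^3\times\F$, let $A_\chi=(P_\chi C_\Lambda)^*(P_\chi C_\Lambda)$. This is a positive semidefinite operator on $L^2(\Omega)$.

\begin{lemma}\label{lem:parabola}
The map $\Lambda$ is balanced and has the following properties:
\newline (a) There are $b\ge0$ and positive filters $R_\omega$, $\omega\in\Omega$, such that for all $1\le p<\infty$,
\[
\|R_\omega b-\one_{\{\Lambda=\omega\}}\|_p^p\le q^{-1}+q^{p-2}.
\]
(b) $\sum_\chi\tr A_\chi=27$ and $\sum_\chi\|A_\chi\|_\HS\le27\theta$, where $\theta=215/216$.
\end{lemma}

\begin{proof}
For fixed $h$ and $x$, the map $y\mapsto\lambda_h$ is a bijection of $\F$. So $\lambda$ is uniform on each record, and $\Lambda$ is balanced.

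Let $e_1,e_2,e_3$ be the standard basis of $\F^3$. On the record $h$, let $b$ be the indicator of the parabola $\{(-te_h,-t^2):t\in\F\}$. Define
\[
R_\omega b(h,x,y)=\sum_{a\in\F^3:\ (\Tr a_i)_i=\omega}b\big(h,\,x-a,\,y-Q(a)\big).
\]
The term indexed by $a$ is nonzero exactly when $a=x+te_h$ and $y=Q(a)-t^2$ for some $t$. The last equation reads
\[
y=Q(x)+2tx_h .
\]
If $x_h\ne0$, it has a unique solution, which gives $a=\lambda(h,x,y)$. So $R_\omega b=\one_{\{\Lambda=\omega\}}$ at such points. If $x_h=0$ and $y\ne Q(x)$, there is no solution and the error is at most $1$. These points have measure at most $q^{-1}$. The remaining points have measure $q^{-2}$, and the error there is at most $q$. This proves (a).

Since $C_\Lambda$ is an isometry, $\sum_\chi A_\chi$ is the identity, which gives the first claim in (b). For the second, consider the orthonormal functions $u_i(\omega)=e^{2\pi\mathrm i\omega_i/3}$, $i=1,2,3$, for which $C_\Lambda u_i=\psi(\lambda_i)$. Let
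\[
\chi(x,y)=\psi(\xi\cdot x+\eta y),\qquad \xi\in\F^3,\quad \eta\in\F\setminus\{0,1\}.
\]
On a record $h\ne i$, the function $\psi(\lambda_i)$ does not depend on $y$, so $P_\chi C_\Lambda u_i(h)=0$. On the record $h=i$, the average over $y$ vanishes unless $x_i=1/(2\eta)$. With this value of $x_i$,
\[
P_\chi C_\Lambda u_i(i)=q^{-3}\sum_{x_l\in\F,\ l\ne i}\psi\big(x_i-\eta Q(x)-\xi\cdot x\big).
\]
The sum is a unimodular multiple of a product of two quadratic Gauss sums, each of modulus $\sqrt q$. The three vectors $P_\chi C_\Lambda u_i$ are therefore orthogonal in $L^2(\{1,2,3\})$, each with squared norm $q^{-4}/3$.

Let $a_1\ge a_2\ge\cdots$ be the eigenvalues of $A_\chi$. We have shown that $a_2\ge q^{-4}/3$ for $q^3(q-2)$ characters. For every character,
\[
\|A_\chi\|_\HS\le(a_1^2+a_2^2)^{1/2}+\sum_{l\ge3}a_l\le\tr A_\chi-\frac{a_2}2 .
\]
Hence $\sum_\chi\|A_\chi\|_\HS\le27-\frac16(1-\frac2q)\le27-\frac18=27\theta$.
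\end{proof}

The point of the lemma is that $\theta<1$ does not depend on $q$, while the error in (a) tends to zero as $q\to\infty$ for every $p<2$.

\subsection{Amplification by products and random labels}

In a product of many copies of $Y_q$, the Hilbert--Schmidt norms of the operators $A_\chi$ become exponentially small in total, compared with their traces. On a few random functions of the labels, such operators act almost as scalars. For a balanced map $D$, we write $C_D^0$ for the restriction of $C_D$ to the functions of zero mean.

\begin{proposition}[\textbf{Reconstructible data with nearly equal singular values}]\label{prop:gadget}
Let $X$ be a set whose cardinality $k\ge3$ is a power of $3$, and let $1\le p<2$ and $\eps>0$. For every sufficiently large $J$ there are a model $Y=I\times\Z_3^d$ with $|I|=3^J$ and a balanced map $D:Y\to X$ such that
\newline (a) $D$ is $(p,\eps)$-reconstructible,
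\newline (b) $\Delta(C_D^0)>1-\eps$.
\end{proposition}

\begin{proof}
Put $\ell=27^J$, and take $J$ so large that $k$ divides $\ell$ and
\begin{equation}\label{eq:J}
2k\theta^J+2k^{3/4}\ell^{-1/4}<\eps .
\end{equation}
Then take $q$ so large that $\delta=(q^{-1}+q^{p-2})^{1/p}$ satisfies $\ell\,((1+\delta)^J-1)<\eps$. Let $Y=Y_q^J$. This is a model with $3^J$ records over the group $\F^{4J}$, which is isomorphic to some $\Z_3^d$. Let $\Lambda_J:Y\to\Omega^J$ apply $\Lambda$ in each coordinate. We will take $D=\phi\circ\Lambda_J$ for a suitable $\phi:\Omega^J\to X$.

Statement (a) holds for every $\phi$. Indeed, for $\omega\in\Omega^J$ the operator $R_\omega=R_{\omega_1}\otimes\dots\otimes R_{\omega_J}$ is a positive filter. The $L^p$ norm is multiplicative on tensor products, so expanding the product and using Lemma \ref{lem:parabola}(a) gives
\[
\|R_\omega b^{\otimes J}-\one_{\{\Lambda_J=\omega\}}\|_p\le(1+\delta)^J-1 .
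\]
Summing over the at most $\ell$ labels in $\phi^{-1}(x)$ proves (a).

For a character $\chi$ of $\F^{4J}$, we now let $A_\chi=(P_\chi C_{\Lambda_J})^*(P_\chi C_{\Lambda_J})$. This is the tensor product of the operators in Lemma \ref{lem:parabola}. Therefore
\begin{equation}\label{eq:tensor}
\sum_\chi\tr A_\chi=\ell,\qquad\sum_\chi\|A_\chi\|_\HS\le\theta^J\ell .
\end{equation}
Choose the values $\phi(\omega)$ independently and uniformly in $X$, and define $F_\phi:L^2_0(X)\to L^2(Y)$ by $F_\phi v=v\circ\phi\circ\Lambda_J$. Fix an orthonormal basis $v_1,\dots,v_{k-1}$ of $L^2_0(X)$ consisting of functions of modulus one, for example the nontrivial characters under an identification of $X$ with $\Z_k$. In this basis, $B_\chi=(P_\chi F_\phi)^*(P_\chi F_\phi)$ has the entries
\[
\langle B_\chi v_a,v_c\rangle=\frac1\ell\sum_{\omega,\omega'}A_\chi(\omega',\omega)\,v_a(\phi(\omega))\,\overline{v_c(\phi(\omega'))},
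\]
where $A_\chi(\omega',\omega)$ are the matrix entries of $A_\chi$. The mean of this entry is $\ell^{-1}\tr A_\chi$ if $a=c$, and zero otherwise.

To bound its variance, group the terms according to the set $\{\omega,\omega'\}$. Different groups are uncorrelated. For two one-point sets this follows from independence. Otherwise some label belongs to a two-point set and not to the other set, and averaging over its image gives zero. The variance is thus at most $2\ell^{-2}\|A_\chi\|_\HS^2$, and
\[
\E\,\big\|B_\chi-\ell^{-1}(\tr A_\chi)\,\mathrm{Id}\big\|_\HS\le2k\ell^{-1}\|A_\chi\|_\HS .
\]
Since $s(P_\chi F_\phi)^2=\lambda_{\min}(B_\chi)$, summing over $\chi$ and using \eqref{eq:tensor} gives $\E\,\Delta(F_\phi)^2\ge1-2k\theta^J$. By \eqref{eq:Lip}, $\Delta(F_\phi)\le\|F_\phi v_1\|_2=1$. So we also have
\[
\E\,\Delta(F_\phi)\ge1-2k\theta^J .
\]

It remains to balance $\phi$. By changing its values on a proportion
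\[
\rho\le\ell^{-1}\sum_{x\in X}\big|\,|\phi^{-1}(x)|-\ell/k\,\big|
\]
of the labels, we get a map $\phi'$ that takes each value exactly $\ell/k$ times. Each $|\phi^{-1}(x)|$ has variance at most $\ell/k$, so $\E\rho\le(k/\ell)^{1/2}$. Moreover $\|F_\phi-F_{\phi'}\|_\HS^2\le4k\rho$. By \eqref{eq:Lip} and \eqref{eq:J},
\[
\E\,\Delta(F_{\phi'})\ge1-2k\theta^J-2k^{3/4}\ell^{-1/4}>1-\eps .
\]
For some outcome, the balanced map $D=\phi'\circ\Lambda_J$ therefore satisfies (b).
\end{proof}

\section{Construction of the transformation}\label{sec:main}

Proposition \ref{prop:gadget} arranges the points of a set $X$ in a $d$-dimensional array. When $X$ is a cyclic model, we use these points as initial conditions, run $S$ from each of them, and write the resulting array out as a single time series. The following proposition shows that nothing is lost in this process.

\begin{proposition}[\textbf{Refinement of a cyclic model}]\label{prop:step}
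Let $X$ be a cyclic model with map $S$, such that $|X|\ge3$ is a power of $3$. Let $1\le p<2$, $\eps>0$ and $m\ge1$. There are a cyclic model $X'$ with map $S'$, having at least $m$ records and with $|X'|$ a power of $3$, and a balanced map $\pi:X'\to X$ such that
\newline (a) $\pi\circ S'=S\circ\pi$ outside a set of measure at most $\eps$,
\newline (b) $\pi$ is $(p,\eps)$-reconstructible,
\newline (c) $\Delta(C_\pi F)\ge\Delta(F)-\eps$ for every isometry $F:E\to L^2_0(X)$.
\end{proposition}

\begin{proof}
Let $N$ be the length of the records of $X$, which is a power of $3$. Apply Proposition \ref{prop:gadget} with $\eps/(2N)$ in place of $\eps$ and with $3^J\ge m$. This gives $D:I\times\Z_3^d\to X$, a function $b$ and filters $R_x$.

We first work over the group $G=\Z_3^d\times\Z_N$, with the balanced map
\[
\Phi:I\times G\to X,\qquad\Phi(h,\gamma,r)=S^rD(h,\gamma).
\]
Put $b'(h,\gamma,r)=b(h,\gamma)\one_{\{r=0\}}$ and $R'_x=\sum_{r\in\Z_N}\tau_{(0,-r)}R_{S^{-r}x}$, where the filters $R_x$ act on the variable $\gamma$. By the triangle inequality,
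\begin{equation}\label{eq:PhiAT}
\|R'_xb'-\one_{\{\Phi=x\}}\|_p<\eps/2 .
\end{equation}
For $f\in L^2_0(X)$, write $f=\sum_\zeta f_\zeta$ with $f_\zeta=P_\zeta f\otimes\zeta$. Each $f_\zeta$ lies in $L^2_0(X)$ and satisfies $f_\zeta\circ S=\zeta f_\zeta$ and $\|f_\zeta\|_2=\|P_\zeta f\|_2$. It follows that
\[
P_{(\chi,\zeta)}C_\Phi f=P_\chi C_D^0f_\zeta
\]
for every character $\chi$ of $\Z_3^d$. Hence $s(P_{(\chi,\zeta)}C_\Phi F)\ge s(P_\chi C_D^0)\,s(P_\zeta F)$, and for every isometry $F:E\to L^2_0(X)$,
\begin{equation}\label{eq:PhiDelta}
\Delta(C_\Phi F)\ge\Delta(C_D^0)\,\Delta(F)\ge\Delta(F)-\eps/2 .
\end{equation}

We now replace $G$ by a cyclic group. Let $L$ be a large power of $3$, and put $N'=NL^{d+1}$ and $X'=I\times\Z_{N'}$. Write each $0\le t<N'$ as
\[
t=t_0+NL\,(t_1+Lt_2+\dots+L^{d-1}t_d),\qquad0\le t_0<NL,\quad0\le t_1,\dots,t_d<L,
\]
and define
\[
\alpha(t)=\big((t_1,\dots,t_d)\bmod3,\ t_0\bmod N\big)\in G,\qquad
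\beta(h,t)=(h,\alpha(t)),\qquad\pi=\Phi\circ\beta .
\]
The map $\alpha$ takes each value equally often, so $\pi$ is balanced. For $g=(\gamma,r)\in G$, with representatives $0\le\gamma_i\le2$ and $0\le r<N$, let
\[
n_g=r+NL\,(\gamma_1+L\gamma_2+\dots+L^{d-1}\gamma_d).
\]
If $t_0<NL-N$ and $t_i<L-2$ for $i=1,\dots,d$, then adding $1$ or $n_g$ to $t$ produces no carry. Thus, outside a set of measure at most $\kappa=(2d+1)/L$,
\begin{equation}\label{eq:carry}
\alpha(t+1)=\alpha(t)+(0,1),\qquad\alpha(t+n_g)=\alpha(t)+g\quad\text{for all }g\in G .
\end{equation}
The first identity proves (a) for large $L$.

For (b), write $R'_x=\sum_gw_g\tau_g$ and apply the positive filter $\sum_gw_g\tau_{n_g}$ to $b'\circ\beta$. The result agrees with $(R'_xb')\circ\beta$ outside a set of measure $\kappa$, and both functions are bounded independently of $L$. So (b) follows from \eqref{eq:PhiAT} for large $L$.

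For (c), we show that different characters of $G$ are sent to almost disjoint sets of frequencies. For a character $\chi$ of $G$, expand $\chi(\alpha(t))=\sum_\zeta c_\chi(\zeta)\zeta^t$ over the $N'$-th roots of unity. Then $\sum_\zeta|c_\chi(\zeta)|^2=1$. By \eqref{eq:carry} and Parseval's identity,
\[
\sum_\zeta|c_\chi(\zeta)|^2\,|\zeta^{n_g}-\chi(g)|^2\le4\kappa\qquad\text{for every }g\in G .
\]
Let $Z_\chi$ be the set of $\zeta$ with $|\zeta^{n_g}-\chi(g)|<1/2$ for all $g$. Distinct characters are at $L^2$ distance $\sqrt2$, so these sets are disjoint. Also
\[
\sum_{\zeta\notin Z_\chi}|c_\chi(\zeta)|^2\le\kappa':=16|G|\kappa .
\]
Put $F'=C_\Phi F$, so that $P_\zeta C_\pi F=\sum_\chi c_\chi(\zeta)P_\chi F'$. Let $\tilde F$ be the map obtained by replacing each $c_\chi$ with $c_\chi\one_{Z_\chi}$ in this formula. For $\zeta\in Z_\chi$ we have $P_\zeta\tilde F=c_\chi(\zeta)P_\chi F'$. Since $\|F'\|_\HS^2=\dim E\le|X|$, we get
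\[
\Delta(\tilde F)^2\ge(1-\kappa')\,\Delta(F')^2,\qquad
\|C_\pi F-\tilde F\|_\HS\le|G|\,(\kappa'|X|)^{1/2}.
\]
As $L\to\infty$ we have $\kappa'\to0$, and $\kappa'$ does not depend on $F$. By \eqref{eq:Lip}, $\Delta(C_\pi F)\ge\Delta(F')-\eps/2$ for all large $L$ and all $F$. Together with \eqref{eq:PhiDelta}, this proves (c).
\end{proof}

Algorithm \ref{alg:main} iterates this refinement. We write a positive filter on $X_j$ as $R(U_j)$, where $R$ is a polynomial of degree less than $N_j$ with nonnegative coefficients.

\begin{algorithm}[H]
\caption{Construction of the cyclic models}\label{alg:main}
\begin{algorithmic}[1]
\STATEx Start with $X_1=\{1\}\times\Z_3$. For $j=1,2,\dots$, carry out the following steps.
\STATE Choose $\eps_j>0$ with $\eps_j|X_j|\le2^{-j}$. If $j\ge2$, require also that $\eps_j\le\eps_{j-1}/2$ and
\begin{equation}\label{eq:choice}
K_j\,(2N_j\eps_j)^{1/2}\le\eps_{j-1},\qquad\text{where }K_j=\|b_j\|_\infty\max_{x\in X_{j-1}}R_{j,x}(1).
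\end{equation}
\STATE Apply Proposition \ref{prop:step} to $X_j$, with $p=p_j:=2-1/j$, $\eps=\eps_j$ and $m=j$. Call the resulting model $X_{j+1}$ and the resulting map $\pi_j$.
\STATE From part (b) of that proposition, record $b_{j+1}\ge0$ and polynomials $R_{j+1,x}$ with
\begin{equation}\label{eq:stage}
\|R_{j+1,x}(U_{j+1})b_{j+1}-\one_{\{\pi_j=x\}}\|_{p_j}<\eps_j,\qquad x\in X_j .
\end{equation}
\end{algorithmic}
\end{algorithm}

\begin{proposition}[\textbf{An approximately transitive system of infinite multiplicity}]\label{prop:main}
There is an invertible measure-preserving transformation $T$ of a nonatomic standard probability space such that
\newline (a) $T$ is AT($p$) for every $1\le p<2$, and in particular approximately transitive,
\newline (b) $T$ has homogeneous spectrum of infinite multiplicity,
\newline (c) $T$ is weakly mixing and rigid.
\end{proposition}

\begin{proof}
The models of Algorithm \ref{alg:main} satisfy \eqref{eq:commute} and \eqref{eq:eps}. Let $T$ be the ergodic transformation given by Proposition \ref{prop:limit}. They also satisfy \eqref{eq:keep} and $|I_j|\to\infty$, so (b) follows from Proposition \ref{prop:mult}.

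For (a), we transfer \eqref{eq:stage} from the data to the space of observables. The functions $R_{j+1,x}(U)b_{j+1}$ and $R_{j+1,x}(U_{j+1})b_{j+1}$ take values in $[0,K_{j+1}]$. By Proposition \ref{prop:limit}(a), they agree outside a set of measure $2N_{j+1}\eps_{j+1}$. By \eqref{eq:choice}, their distance in $L^2$ is at most $\eps_j$. Consequently, if $p\le p_j$,
\[
\|R_{j+1,x}(U)b_{j+1}-\one_{\{z_j=x\}}\|_p\le2\eps_j,\qquad x\in X_j .
\]
Fix $p<2$. Any finite family of nonnegative functions in $L^p$ can be approximated by their conditional expectations on some $X_i$. So it suffices to treat nonnegative functions $f_1,\dots,f_n$ on $X_i$. For $j\ge i$, regard them as functions on $X_j$ and put
\[
R_l=\sum_{x\in X_j}f_l(x)\,R_{j+1,x},\qquad l=1,\dots,n .
\]
These polynomials have nonnegative coefficients. For all large $j$,
\[
\|R_l(U)b_{j+1}-f_l\|_p\le2\eps_j|X_j|\,\|f_l\|_\infty\le2^{1-j}\|f_l\|_\infty .
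\]
This is \eqref{eq:AT} with $f=b_{j+1}$.

An eigenvalue of $U$ on $L^2_0$ would have infinite multiplicity by (b), whereas eigenvalues of an ergodic system are simple. Hence there is none, and $T$ is weakly mixing. Finally, $S_j^{N_j}$ is the identity and $N_j\eps_j\to0$. By Proposition \ref{prop:limit}(a), $U^{N_j}$ tends strongly to the identity, so $T$ is rigid.
\end{proof}

\begin{remark}
The hypothesis $p<2$ is needed only to make the term $q^{p-2}$ in Lemma \ref{lem:parabola}(a) small. It cannot be dropped, since AT($2$) implies simple spectrum \cite{HR}.
\end{remark}

\section{Applications}\label{sec:applications}

\subsection{Funny rank one}

A system has \emph{funny rank one} if there are measurable sets $A_j$ and finite sets $\Theta_j\subset\Z$ such that the sets $T^tA_j$, $t\in\Theta_j$, are disjoint, and every measurable set is approximated by unions of them as $j\to\infty$. Such a system is AT($p$) for every finite $p$, as one sees by taking for $f$ a translate of $\one_{A_j}$. In particular it has simple spectrum \cite{Fer,HR}.

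\begin{corollary}
There is a weakly mixing AT transformation which is not of funny rank one, and is not a factor of any transformation of funny rank one.
\end{corollary}

\begin{proof}
Simple spectrum passes to factors, and the transformation of Proposition \ref{prop:main} does not have it.
\end{proof}

\subsection{Flows of weights}

By the theorems of Krieger \cite{Kr} and of Connes and Woods \cite{CW}, every properly ergodic AT flow is the flow of weights of an ITPFI factor of type $\mathrm{III}_0$. For a probability-preserving flow, AT is defined by \eqref{eq:AT} with $p=1$ and with nonnegative combinations of translates by real times.

\begin{corollary}
There is an ITPFI factor of type $\mathrm{III}_0$ whose flow of weights preserves a probability measure and has infinite spectral multiplicity.
\end{corollary}

\begin{proof}
Let $T$ be as in Proposition \ref{prop:main}, and take its suspension flow on $M\times[0,1)$. This flow is ergodic and, since $M$ is nonatomic, properly ergodic. Finitely many nonnegative integrable functions can be approximated by sums of functions $f_i\otimes\one_{[l/n,(l+1)/n)}$ with $f_i\ge0$ and a common $n$. By \eqref{eq:AT}, all of these are close to nonnegative combinations of translates of one function $f\otimes\one_{[0,1/n)}$. So the flow is AT.

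On $L^2_0(M)\otimes L^2[0,1)$, its Koopman representation is induced from that of $T$ on $L^2_0(M)$. The latter is a direct sum of infinitely many copies of one representation, and so the same is true of the former.
\end{proof}

\subsection{Regression on a single trajectory}

By Birkhoff's theorem, Proposition \ref{prop:main} can be read back as a statement about data from almost every trajectory of $T$. Any finite list of bounded nonnegative observables can be fitted by nonnegative combinations of the columns of the Hankel matrix of one well-chosen observable, with arbitrarily small mean absolute error. For least squares the situation is the opposite. Given any finite list of observables in $L^2$, some bounded nonnegative observable lies at positive distance from the span of their Krylov sequences. In the limit of long trajectories, its root mean square residual against their Hankel matrices is at least that distance, however many delays are used.

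\section{Summary and future work}\label{sec:summary}

We have shown that an approximately transitive transformation can have homogeneous spectrum of infinite multiplicity. Hence AT implies neither simple spectrum nor funny rank one, and AT($p$) differs from AT($2$) for every $p<2$. The proof treats both properties as statements about data matrices. Approximate transitivity concerns nonnegative combinations of the columns of a Hankel matrix, and multiplicity concerns singular values at each frequency. A parabola over a finite field separates the two, and the convergence of Gramians carries the separation over to the Koopman operator.

Our example is rigid, because the passage to a cyclic group in Proposition \ref{prop:step} repeats each block many times. We do not know whether a mixing AT transformation can have multiplicity greater than one. The construction also makes the number of records tend to infinity, and it leaves open which finite multiplicities occur for AT transformations.

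\end{document}
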